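\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}

\newcommand{\arc}[2]{\langle #1,#2\rangle}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}

\begin{document}

\title{The Integrality Gap of the Bottleneck Asymmetric Traveling Salesman Problem Is Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the integrality gap of the Held-Karp relaxation for the {\it bottleneck asymmetric traveling salesman problem} is exactly 3: a digraph whose relaxation is feasible has a Hamiltonian cube, but need not have a Hamiltonian square. This answers a question of An, Kleinberg, and Shmoys with the best possible constant. The upper bound comes from an additive rounding theorem. If a fractional tour passes $d(v)$ units through each vertex $v$, then its support contains a spanning circuit that visits each $v$ at most $\lceil d(v)\rceil+1$ times. The same theorem bounds the integrality gap of the min-sum problem with unit or node-weighted costs by 3, and by 2 when an optimal fractional solution has integral degrees. Our bounds give polynomial-time approximations of the optimal {\it values}; we do not prove that the tours themselves can be found in polynomial time.
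\end{abstract}

\section{Introduction}\label{s:int}

This paper concerns the {\it bottleneck asymmetric traveling salesman problem}. We are given $n$ vertices and nonnegative costs that obey the triangle inequality but need not be symmetric, and we seek a Hamiltonian cycle whose most expensive arc is as cheap as possible. The natural lower bound is the smallest threshold $\tau^*$ for which the Held-Karp relaxation~\cite{HK} has a solution on the arcs of cost at most $\tau^*$. We determine the exact strength of this bound: the optimum is always at most $3\tau^*$, and there is an instance in which it equals $3\tau^*$. In particular, the optimal value can be approximated within a factor of 3 in polynomial time. No factor below 2 is possible unless P=NP, as instances with costs 1 and 2 show.

For symmetric costs, Lau~\cite{L81} and Parker and Rardin~\cite{PR} obtained a 2-approximation algorithm from Fleischner's theorem~\cite{F74} that the square of a 2-connected graph is Hamiltonian. For asymmetric costs, An, Kleinberg, and Shmoys~\cite{AKS} gave an $O(\log n/\log\log n)$-approximation algorithm. They showed that a spanning circuit with at most $m$ visits to each vertex can be shortcut to a Hamiltonian cycle in the $(2m-1)$st power of the digraph, and they obtained such a circuit from the thin trees of Asadpour, Goemans, M\k{a}dry, Oveis Gharan, and Saberi~\cite{AGMOS}. They asked whether some fixed power of every digraph with a feasible Held-Karp relaxation is Hamiltonian, and whether the symmetric guarantee of 2 can be matched.

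Their reduction turns a $\beta$-thin tree into a guarantee of $2\lceil4\beta\rceil-1$, so progress on thin trees carries over. The work of Anari and Oveis Gharan~\cite{AO} gives an integrality gap of $(\log\log n)^{O(1)}$. The recent proof of the strong thin tree conjecture by OpenAI~\cite{OAI1,OAI2} gives a constant gap and a constant-factor approximation algorithm, with an unspecified constant. However, $\beta\geq1$ whenever $n\geq3$, so this guarantee is never below 7.

Our main result is a direct rounding theorem for spanning circuits. If a circulation sends at least one unit out of every nonempty proper vertex set and passes $d(v)$ units through $v$, then its support contains a spanning circuit with at most $\lceil d(v)\rceil+1$ visits to each $v$ (Theorem~\ref{t:round}). In particular, every digraph with a feasible Held-Karp relaxation has a spanning circuit that visits no vertex more than twice, and so its cube is Hamiltonian (Theorem~\ref{t:main}). We also construct such a digraph whose square is not Hamiltonian (Theorem~\ref{t:lower}).

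The rounding theorem has consequences for the min-sum problem as well. Svensson~\cite{Sve} proved a constant integrality gap for node-weighted costs, and Svensson, Tarnawski, and V\'egh~\cite{STV} did so for general costs. Following improvements by Traub and Vygen~\cite{TV}, Vygen~\cite{Vyg} obtained a bound of $3+2\sqrt2\approx5.83$ for unit costs, and Hajiaghayi and Yun~\cite{HY} obtained a bound below $12.27$ in general. All of these results come with polynomial-time algorithms. The best known lower bound is 2, due to Charikar, Goemans, and Karloff~\cite{CGK}, and it holds for unit costs as well~\cite{KTV}. We prove an upper bound of 3 for node-weighted costs, which include unit costs, and an upper bound of 2 if in addition some optimal fractional solution has integral degrees.

Additive guarantees on degrees are known for several other spanning structures. F\"urer and Raghavachari~\cite{FR} gave one for spanning trees, and Bansal, Khandekar, and Nagarajan~\cite{BKN} gave one for arborescences. The result closest to ours is due to Hasanvand~\cite{Has}, who proved the conjecture of Jackson and Wormald~\cite{JW} that every $\frac1{m-1}$-tough undirected graph has a spanning circuit with at most $m$ visits to each vertex. He starts from a spanning tree of small degree and corrects the parities of its degrees. In a digraph, one must instead correct the differences between indegrees and outdegrees. These differences add up over a set of vertices, and the total may have to be routed through a small separator. A tree of small degree is therefore not enough.

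We follow An et al.~\cite{AKS} in completing a tree to a spanning circuit by a circulation with vertex capacities. What is new is the choice of the tree. We start with an arbitrary arborescence and large capacities, and lower the capacities one unit at a time. The only obstacle is a cut that is tight in the circulation problem. A counting argument shows that, behind every such cut, some subtree can be reattached along a directed path so as to remove one tree arc from the cut. We install this path one arc at a time, beginning at its far end. An arc may in turn be blocked by smaller tight cuts, and we treat these recursively. The key point is that the recursion takes place away from the head of the blocked arc, so it cannot undo the part of the path that is already installed. The recursive removal of obstacles is in the spirit of F\"urer and Raghavachari~\cite{FR} and of Haxell~\cite{Hax}.

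Section~\ref{s:pre} fixes notation and states the two earlier results on which the rounding relies. Section~\ref{s:alg} proves the upper bound, and Section~\ref{s:low} the matching lower bound. Section~\ref{s:rel} gives applications to related problems, and Section~\ref{s:opd} lists some open questions.

We stress one limitation. Our procedure terminates, but we have no polynomial bound on its running time. Thus we obtain integrality gaps and polynomial-time estimates of optimal values, and not a polynomial-time algorithm that outputs a 3-approximate tour.

\section{Preliminaries}\label{s:pre}

Let $G=(V,A)$ be a digraph on $n\geq2$ vertices, without loops or parallel arcs. For $R\subseteq V$, we write $\delta^+(R)$ and $\delta^-(R)$ for the sets of arcs leaving and entering $R$, and $G[R]$ for the induced subgraph. For a vector $y$ and a set $B$ of its indices, let $y(B):=\sum_{b\in B}y(b)$. The power $G^p$ has an arc $\arc uv$ whenever $u\neq v$ and $G$ has a path from $u$ to $v$ with at most $p$ arcs.

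A \emph{circuit} is a closed directed walk, which may repeat vertices and arcs. It \emph{visits} a vertex as many times as it leaves that vertex. For $k:V\to\mathbb Z_{>0}$, a \emph{$k$-circuit} is a circuit that visits every vertex $v$ at least once and at most $k(v)$ times.

The \emph{Held-Karp relaxation} of $G$ is the system
\begin{equation}\label{e:hk}
\begin{cases}
x(\delta^+(v))=x(\delta^-(v))=1,&\forall v\in V;\\
x(\delta^+(R))\geq1,&\forall R\subsetneq V,\ R\neq\emptyset;\\
x\in\mathbb R_{\geq0}^A.
\end{cases}
\end{equation}
It is feasible whenever $G$ is Hamiltonian, and it can be solved in polynomial time~\cite{GLS}. We will also use the version in which the degrees are not fixed.

\begin{definition}
A \emph{fractional tour} of $G$ is a vector $x\in\mathbb R_{\geq0}^A$ such that $x(\delta^+(v))=x(\delta^-(v))$ for all $v\in V$ and $x(\delta^+(R))\geq1$ for all nonempty $R\subsetneq V$. Its \emph{degree} at $v$ is $d_x(v):=x(\delta^+(v))$.
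\end{definition}

Note that $d_x(v)\geq1$, and that the support of a fractional tour is strongly connected.

An et al.~\cite[Lemmas 2 and 3]{AKS} prove the following shortcutting lemma. They cut the circuit into blocks of $m$ consecutive visits and use Hall's theorem to choose distinct vertices from the blocks.

\begin{lemma}[\cite{AKS}]\label{l:short}
Suppose that a circuit visits every vertex of $G$ at least once and at most $m$ times. Then one can select one visit to each vertex so that consecutive selected visits are at most $2m-1$ arcs apart along the circuit. In particular, $G^{2m-1}$ is Hamiltonian.
\end{lemma}

We also need Hoffman's circulation theorem; see Schrijver~\cite[Chapter 11]{Sch}.

\begin{lemma}[Hoffman]\label{l:hoff}
Consider a network with integral lower bounds $\ell$ and integral or infinite upper bounds $\mu\geq\ell$ on its arcs. It has an integral circulation within these bounds if and only if $\ell(\delta^+(R))\leq\mu(\delta^-(R))$ for every set $R$ of nodes.
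\end{lemma}

\section{Rounding Procedure}\label{s:alg}

This section proves the rounding theorem and the upper bound of 3. We first describe the cuts that can prevent an arborescence from being completed to a $k$-circuit. We then show that a heavily used cut contains a path along which the arborescence can be rerouted, and finally that the rerouting can be carried out without violating any other cut.

Until the proof of Theorem~\ref{t:ample} is complete, $G$ is strongly connected and $r\in V$ is a fixed root. An \emph{arborescence} $T$ is a spanning tree of $G$ directed towards $r$. Thus each $v\neq r$ has one outgoing arc $\arc v{p_T(v)}$ in $T$. Let $P_T(v)$ be the path from $v$ to $r$ in $T$, and let
\[
D_T(u):=\{v\in V\mid u\text{ lies on }P_T(v)\}
\]
be the set of descendants of $u$, including $u$ itself.

\begin{definition}
A \emph{separation} is a pair $S=(W,U)$ with $W\subseteq U\subseteq V$ such that every arc with its head in $W$ has its tail in $U$. We write
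\[
W_S:=W,\qquad U_S:=U,\qquad Z_S:=U\setminus W,
\]
\[
\delta(S):=\{\arc uv\in A\mid u\in U,\ v\notin W\}.
\]
The separations $(\emptyset,\emptyset)$ and $(V,V)$ are \emph{trivial}.
\end{definition}

A walk can enter $W_S$ only from $Z_S$. Since $G$ is strongly connected, $Z_S\neq\emptyset$ for every nontrivial $S$. We write $X\leq S$ if $W_X\subseteq W_S$ and $U_X\subseteq U_S$. The componentwise intersection $X\wedge S$ and union $X\vee S$ of two separations are again separations. For every $y\in\mathbb R^A$, the definition gives
\begin{equation}\label{e:mod}
y(\delta(S))=\sum_{u\in U_S}y(\delta^+(u))-\sum_{v\in W_S}y(\delta^-(v)).
\end{equation}

Fix capacities $k:V\to\mathbb Z_{>0}$. The \emph{slack} of $S$ with respect to a multiset $F$ of arcs is the integer
\[
\sigma_F(S):=k(Z_S)-|F\cap\delta(S)|,
\]
where arcs are counted with multiplicity. We call $F$ \emph{feasible} if every slack is nonnegative, and we call $S$ \emph{tight} for $F$ if $\sigma_F(S)=0$. The trivial separations are always tight. From \eqref{e:mod} and $k(Z_S)=k(U_S)-k(W_S)$, we have
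\begin{equation}\label{e:uncross}
\sigma_F(X\wedge S)+\sigma_F(X\vee S)=\sigma_F(X)+\sigma_F(S).
\end{equation}
Hence, if $F$ is feasible, its tight separations are closed under $\wedge$ and $\vee$.

\begin{lemma}\label{l:circ}
If there is a feasible arborescence, then $G$ has a $k$-circuit.
\end{lemma}
\begin{proof}
Let $T$ be a feasible arborescence. Split each vertex $v$ into nodes $v_i$ and $v_o$, joined by an arc $\arc{v_i}{v_o}$ with lower bound 0 and upper bound $k(v)$. Replace each $\arc uv\in A$ by $\arc{u_o}{v_i}$. This arc has infinite upper bound, and its lower bound is 1 if $\arc uv\in T$ and 0 otherwise.

Given a set $R$ of nodes, let $W:=\{v\mid v_i\in R\}$ and $U_0:=\{v\mid v_o\in R\}$. If an arc of $G$ has its head in $W$ and its tail outside $U_0$, then $\mu(\delta^-(R))$ is infinite. Otherwise $S:=(W,U_0\cup W)$ is a separation, and
\[
\ell(\delta^+(R))\leq|T\cap\delta(S)|\leq k(U_0\setminus W)=\mu(\delta^-(R)).
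\]
Lemma~\ref{l:hoff} therefore gives an integral circulation. It corresponds to a multiset of arcs of $G$ that contains $T$ and in which each vertex $v$ has equal indegree and outdegree, both at most $k(v)$. This multigraph is connected and spanning, so its Eulerian circuit is a $k$-circuit.
\end{proof}

We next examine how an arborescence $T$ crosses a separation $S$. The arcs of $T\cap\delta(S)$ are called \emph{exits}. A vertex $u$ is \emph{free} if it is the tail of an exit and $D_T(u)\subseteq W_S$.

\begin{lemma}\label{l:free}
At most $|Z_S\setminus\{r\}|$ exits have a tail that is not free. If $u$ is free, then $D_T(u)$ contains neither $r$ nor the tail of any other exit. In particular, the sets $D_T(u)$ for free $u$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Consider an exit whose tail $u$ is not free, and choose $v\in D_T(u)\setminus W_S$. Let $z$ be the last vertex outside $W_S$ on the path from $v$ to $u$ in $T$. Either $z=u$ or $p_T(z)\in W_S$. In both cases $z\in Z_S\setminus\{r\}$. The exit is the first arc of $P_T(z)$ whose head is outside $W_S$, so it is determined by $z$. This proves the first statement.

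Now let $u$ be free. Since $u\neq r$, we have $r\notin D_T(u)$. Every $v\in D_T(u)\setminus\{u\}$ has $p_T(v)\in D_T(u)\subseteq W_S$, so $v$ is not the tail of an exit. Finally, two sets of descendants are either nested or disjoint, and we have just excluded nesting.
\end{proof}

\begin{definition}
An \emph{escape path} for $T$ and $S$ is a simple directed path $v_0,\ldots,v_j$ in $G[W_S]$ such that $v_0$ is free and $v_j\notin D_T(v_0)$. The capacities $k$ are \emph{ample} if an escape path exists for every arborescence $T$ and every nontrivial separation $S$ with $|T\cap\delta(S)|\geq k(Z_S)$.
\end{definition}

Note that if $k$ is ample, then so is every $k'\geq k$. The next lemma is the only place where the procedure uses the fractional tour.

\begin{lemma}\label{l:ample}
Let $x$ be a fractional tour that is positive on every arc of $G$. If $k(v)\geq d_x(v)+1$ for all $v$, then $k$ is ample.
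\end{lemma}
\begin{proof}
Let $S$ be nontrivial, and write $W:=W_S$ and $Z:=Z_S$. Suppose that $T$ has at least $k(Z)$ exits but no escape path. Let $q$ be the number of free vertices, and let $B$ be the set of exits whose tails are not free. Then
\begin{equation}\label{e:many}
q+|B|\geq k(Z)\geq d_x(Z)+|Z|.
\end{equation}

For each free $u$, let $R_u$ be the set of vertices reachable from $u$ in $G[W]$. As there is no escape path, $R_u\subseteq D_T(u)$. By Lemma~\ref{l:free}, the sets $R_u$ are pairwise disjoint nonempty proper subsets of $V$, and none contains the tail of an arc of $B$. Every arc leaving $R_u$ has its head outside $W$, and so belongs to $\delta(S)$. Using \eqref{e:mod} and flow conservation, we obtain
\begin{equation}\label{e:few}
d_x(Z)=x(\delta(S))\geq\sum_{u\text{ free}}x(\delta^+(R_u))+x(B)\geq q+x(B).
\end{equation}
Together, \eqref{e:many} and \eqref{e:few} give $|B|\geq|Z|+x(B)$. Since $Z\neq\emptyset$, the set $B$ is nonempty, and hence $x(B)>0$. Thus $|B|>|Z|$, contradicting Lemma~\ref{l:free}.
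\end{proof}

Redirecting $T$ along an escape path would remove an exit, but it might also violate many other separations. We therefore change one arc at a time, and only when there is room for the new arc.

\begin{definition}
Let $T$ be a feasible arborescence and $S$ a separation. Suppose that $\arc ab\in A$ satisfies
\begin{enumerate}
\item[(i)] $D_T(a)\subseteq W_S$ and $b\in W_S\setminus D_T(a)$;
\item[(ii)] $\arc ab\notin\delta(X)$ for every separation $X$ that is tight for $T$.
\end{enumerate}
Then replacing $\arc a{p_T(a)}$ by $\arc ab$ is called an \emph{$S$-move}.
\end{definition}

Condition (i) implies that $a\neq r$. If $X\leq S$, then every $X$-move is also an $S$-move.

\begin{lemma}\label{l:move}
Let $T'$ be obtained from a feasible arborescence $T$ by an $S$-move. Then:
\begin{enumerate}
\item[(a)] $T'$ is a feasible arborescence, and $T'\cap\delta(S)\subseteq T\cap\delta(S)$;
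\item[(b)] $P_{T'}(v)=P_T(v)$ for every $v\notin W_S$;
\item[(c)] if $S$ is tight for $T$ and $Y$ is tight for $T'$, then $Y\vee S$ is tight for $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $b\notin D_T(a)$, the result $T'$ is an arborescence. Only vertices in $D_T(a)\subseteq W_S$ change their paths, which proves (b). Let $F$ be the multiset $T+\arc ab$. Slacks are integers, so $F$ is feasible by (ii). Hence $T'\subseteq F$ is feasible. Since $b\in W_S$, the new arc is not in $\delta(S)$. This proves (a).

For (c), we have $0\leq\sigma_F(Y)\leq\sigma_{T'}(Y)=0$ and $\sigma_F(S)=\sigma_T(S)=0$. By \eqref{e:uncross}, $Y\vee S$ is tight for $F$. The arc $\arc ab$ is not in $\delta(Y\vee S)$, again because $b\in W_S$. Thus $Y\vee S$ is tight for $T$.
\end{proof}

Call a separation $S$ \emph{relievable} if, from every feasible arborescence for which $S$ is tight, some finite sequence of $S$-moves leads to an arborescence for which $S$ is not tight. For a separation $S$ and a vertex $b\in W_S$, let
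\[
\mathcal X(S,b):=\{X\mid X\text{ is a separation},\ X\leq S,\ b\notin W_X\}.
\]
This family contains $(\emptyset,\emptyset)$ and is closed under $\vee$. The next two lemmas form the recursion.

\begin{lemma}\label{l:clear}
Suppose that every nontrivial member of $\mathcal X(S,b)$ is relievable. Then, from every feasible arborescence, some finite sequence of $S$-moves leaves the path from $b$ to $r$ unchanged and leads to an arborescence for which $(\emptyset,\emptyset)$ is the only tight member of $\mathcal X(S,b)$.
\end{lemma}
\begin{proof}
By \eqref{e:uncross}, the family $\mathcal X(S,b)$ has a largest tight member $X$. Suppose that $X\neq(\emptyset,\emptyset)$. Then $X$ is nontrivial, since $b\notin W_X$. Apply a sequence of $X$-moves that makes $X$ non-tight, and stop as soon as this happens. These moves are $S$-moves, and by Lemma~\ref{l:move}(b) they preserve the path from $b$ to $r$.

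We claim that, throughout the sequence, every tight $Y\in\mathcal X(S,b)$ satisfies $Y\leq X$. This holds initially. Suppose that it holds before some move, and let $Y\in\mathcal X(S,b)$ be tight after that move. Since $X$ was tight before the move, so was $Y\vee X$, by Lemma~\ref{l:move}(c). As $Y\vee X\in\mathcal X(S,b)$, we get $Y\vee X\leq X$, which proves the claim.

At the end of the sequence $X$ is not tight, so the largest tight member of $\mathcal X(S,b)$ has strictly decreased. After at most $2n$ repetitions it is $(\emptyset,\emptyset)$.
\end{proof}

\begin{lemma}\label{l:relief}
If $k$ is ample, then every nontrivial separation is relievable.
\end{lemma}
\begin{proof}
We use induction on $|W_S|$. Let $S$ be a nontrivial separation that is tight for a feasible arborescence $T$. Since $k$ is ample, there is an escape path $v_0,\ldots,v_j$. Let $u:=v_0$ and $t:=p_T(u)$, so that $\arc ut$ is an exit.

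We modify $T$ by $S$-moves and stop if $S$ ever ceases to be tight. Until then, Lemma~\ref{l:move}(a) shows that the set of exits does not change, so $\arc ut$ remains in $T$. By Lemma~\ref{l:move}(b), no vertex outside $W_S$ becomes a descendant of $u$, so $D_T(u)\subseteq W_S$ remains true. We maintain an index $i\geq1$ such that
\begin{equation}\label{e:inv}
v_i\notin D_T(u).
\end{equation}
Initially $i=j$. It suffices to show that we can always either stop or decrease $i$.

Let $a:=v_{i-1}$ and $b:=v_i$. Every $X\in\mathcal X(S,b)$ has $|W_X|<|W_S|$, so the induction hypothesis allows us to apply Lemma~\ref{l:clear} to $S$ and $b$. Assume that $S$ is still tight afterwards. The path from $b$ to $r$ has not changed, so \eqref{e:inv} still holds. If $a\notin D_T(u)$, then $i-1\geq1$ and we decrease $i$.

Otherwise, $D_T(a)\subseteq D_T(u)\subseteq W_S$ and $b\in W_S\setminus D_T(u)$, so $\arc ab$ satisfies condition (i). Suppose that $\arc ab\in\delta(X)$ for a tight separation $X$. Then $a\in U_X$ and $b\notin W_X$. Hence $X\wedge S$ is a tight member of $\mathcal X(S,b)$ with $a\in U_{X\wedge S}$, contrary to the conclusion of Lemma~\ref{l:clear}. Thus condition (ii) holds as well, and we perform the $S$-move that inserts $\arc ab$.

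If $i=1$, this move removes the exit $\arc ut$, and $S$ is no longer tight. If $i>1$, then $a\neq u$, and the new path from $a$ to $r$ consists of $\arc ab$ followed by $P_T(b)$. This path avoids $u$, so \eqref{e:inv} now holds for $i-1$.
\end{proof}

Lemmas~\ref{l:circ}, \ref{l:clear}, and \ref{l:relief} allow us to lower the capacities to any ample target.

\begin{theorem}\label{t:ample}
If $G$ is strongly connected and $k$ is ample, then $G$ has a $k$-circuit.
\end{theorem}
\begin{proof}
If all capacities are at least $n$, every arborescence is feasible. Hence we can choose integral capacities $k'\geq k$ that admit a feasible arborescence, with $k'(V)$ as small as possible. Suppose that $k'(b)>k(b)$ for some vertex $b$.

The capacities $k'$ are ample. Apply Lemmas~\ref{l:relief} and \ref{l:clear} with these capacities, $S=(V,V)$, and the vertex $b$. We obtain a feasible arborescence for which no separation $X$ with $b\in Z_X$ is tight. Decreasing $k'(b)$ by one lowers the slacks of exactly these separations, each by one, so the arborescence remains feasible. This contradicts the choice of $k'$. Thus $k'=k$, and Lemma~\ref{l:circ} applies.
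\end{proof}

\begin{theorem}\label{t:round}
For every fractional tour $x$ of a digraph, the support of $x$ contains a circuit that visits each vertex $v$ at least once and at most $\lceil d_x(v)\rceil+1$ times.
\end{theorem}
\begin{proof}
Delete the arcs outside the support of $x$. The remaining digraph is strongly connected, and the capacities $k(v):=\lceil d_x(v)\rceil+1$ are ample for it by Lemma~\ref{l:ample}. Apply Theorem~\ref{t:ample}.
\end{proof}

Given a metric cost $c$, let $G_{\leq\tau}$ be the digraph of all arcs of cost at most $\tau$. Let $\tau^*$ be the least $\tau$ for which \eqref{e:hk} is feasible for $G_{\leq\tau}$, and let $\OPT$ be the optimal bottleneck cost.

\begin{theorem}\label{t:main}
If the Held-Karp relaxation of $G$ is feasible, then $G$ has a circuit that visits every vertex once or twice, and $G^3$ is Hamiltonian. Consequently,
\[
\tau^*\leq\OPT\leq3\tau^*
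\]
for every instance of the bottleneck asymmetric traveling salesman problem under a metric cost, and $\OPT$ can be estimated within a factor of 3 in deterministic polynomial time.
\end{theorem}
\begin{proof}
A solution of \eqref{e:hk} is a fractional tour with all degrees equal to 1. The first statement therefore follows from Theorem~\ref{t:round} and Lemma~\ref{l:short} with $m=2$.

Since $G_{\leq\OPT}$ is Hamiltonian, $\tau^*\leq\OPT$. By the triangle inequality, every arc in the cube of $G_{\leq\tau^*}$ costs at most $3\tau^*$, and so $\OPT\leq3\tau^*$. Finally, $\tau^*$ is one of the arc costs, and it can be found by testing \eqref{e:hk} for each of them.
\end{proof}

\section{Matching Lower Bound}\label{s:low}

In this section, we show that the cube in Theorem~\ref{t:main} cannot be replaced by the square. The idea is to build a two-way link on which every Hamiltonian cycle of the square induces a net flow of $\pm1$ or $\pm2$. We then arrange six links as the edges of $K_4$, which admits no such flow.

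\begin{theorem}\label{t:lower}
There exists a digraph $G$ whose Held-Karp relaxation is feasible and whose square is not Hamiltonian. Under the shortest-path metric of $G$, we have $\tau^*=1$ and $\OPT=3$.
\end{theorem}
\begin{proof}
We first construct an auxiliary digraph $H$.
\begin{itemize}
\item For each $i\in\{1,2,3,4\}$, take a directed triangle on three vertices $t_{ij}$, where $j\in\{1,2,3,4\}\setminus\{i\}$.
\item For each pair $i<j$, join $w_0:=t_{ij}$ to $w_8:=t_{ji}$ by a path through seven new vertices $w_1,\ldots,w_7$, with arcs in both directions. We call this path a \emph{link}.
\end{itemize}
Every vertex of $H$ has indegree and outdegree 2. To obtain $G$, replace each vertex $v$ of $H$ by a directed path $Q_v$. This path has three vertices if $v$ is one of $w_1,w_3,w_5,w_7$ on some link, and two vertices otherwise. Each arc $\arc uv$ of $H$ becomes an arc from the last vertex of $Q_u$ to the first vertex of $Q_v$.

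\begin{claim}
The Held-Karp relaxation of $G$ is feasible.
\end{claim}
\begin{proof}
The digraph $H$ remains strongly connected after any one arc is deleted. An arc of a link can be bypassed by going back to one end of that link, crossing the rest of $H$, and entering the link from its other end. A triangle arc $\arc{t_{ij}}{t_{il}}$ can be bypassed through the links $ij$, $jl$, $li$ and the triangles $j$ and $l$. Hence at least two arcs leave every nonempty proper vertex set of $H$.

Let $x$ be 1 on the arcs of the paths $Q_v$, and $\frac12$ on all other arcs of $G$. The degree constraints hold, so $x(\delta^+(R))=x(\delta^-(R))$ for every $R$. If $R$ splits some $Q_v$, an arc of value 1 enters or leaves $R$. Every other nonempty proper set $R$ corresponds to a vertex set of $H$, and at least two arcs of value $\frac12$ leave it.
\end{proof}

Suppose now that $G^2$ has a Hamiltonian cycle. Expand it into a circuit of $G$, and \emph{mark} the visits that belong to the Hamiltonian cycle. Each vertex has exactly one marked visit, and no two consecutive visits are both unmarked.

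Whenever the circuit enters $Q_v$, it traverses all of $Q_v$ and marks at least one of its first two vertices. Thus $Q_v$ is traversed once or twice. Contracting the paths $Q_v$ gives a circuit $C$ of $H$ that visits every vertex once or twice. If $Q_v$ is traversed twice, its vertices must be marked alternately by the two traversals. In that case:
\begin{enumerate}
\item[(A)] if $Q_v$ has three vertices, then one of the traversals leaves both the first and the last vertex unmarked;
\item[(B)] if $Q_v$ has two vertices, then one traversal leaves the first vertex unmarked, and the other leaves the last vertex unmarked.
\end{enumerate}

Fix a link. The number of times that $C$ uses $\arc{w_{h-1}}{w_h}$, minus the number of times that it uses $\arc{w_h}{w_{h-1}}$, does not depend on $h$. We call this number the \emph{net flow} of the link. Its absolute value is at most 2.

\begin{claim}
No link has net flow zero.
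\end{claim}
\begin{proof}
Suppose that $C$ uses each of the two arcs between $w_{h-1}$ and $w_h$ exactly $m_h$ times, for $h=1,\ldots,8$. For $1\leq h\leq7$, the vertex $w_h$ is visited $m_h+m_{h+1}\leq2$ times. If $m_h=m_{h+1}=1$, then either both visits to $w_h$ pass straight through, or both return to the side from which they came. In the latter case we call $w_h$ a \emph{break}. We also call the edge $w_{h-1}w_h$ a break if $m_h=0$. The circuit never crosses a break.

There cannot be a break strictly between $w_0$ and $w_4$ and also one strictly between $w_4$ and $w_8$. Otherwise $C$, which visits $w_4$, would be confined to the interior of the link. By symmetry, assume that there is no break between $w_0$ and $w_4$. Then $m_1=m_2=m_3=m_4=1$, and $C$ contains the subwalks $w_1,w_2,w_3$ and $w_3,w_2,w_1$. These subwalks account for both visits to each of the three vertices.

Apply (B) to $w_2$. Suppose that the traversal of $Q_{w_2}$ coming from $w_1$ leaves its first vertex unmarked. Then the other traversal, which continues to $w_1$, leaves its last vertex unmarked. Hence one traversal of $Q_{w_1}$ marks its last vertex, and the other marks its first vertex. This contradicts (A). If instead the traversal coming from $w_3$ leaves its first vertex unmarked, the same contradiction arises at $w_3$.
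\end{proof}

Contract the triangles and regard the links as the edges of $K_4$. The net flows are conserved at each vertex and are nonzero modulo 3. Orient each edge so that its net flow is 1 modulo 3. At every vertex, the indegree and outdegree are then congruent modulo 3 and sum to 3, so every vertex is a source or a sink. This is impossible because $K_4$ is not bipartite.

Thus $G^2$ is not Hamiltonian. The shortest-path metric of $G$ has $\tau^*=1$ and $\OPT\geq3$, and equality follows from Theorem~\ref{t:main}.
\end{proof}

\section{Improved Bounds for Related Problems}\label{s:rel}

In this section, we apply the rounding theorem to other problems, starting with the min-sum objective. A \emph{node-weighted} instance consists of a strongly connected digraph and weights $w:V\to\mathbb R_{\geq0}$, where each arc $\arc uv$ costs $w(u)$. The goal is to find a cheapest spanning circuit. Let $\LP$ denote the least cost of a fractional tour.

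\begin{corollary}\label{c:sum}
Every node-weighted instance has a spanning circuit of cost at most $\LP+2w(V)\leq3\,\LP$. If some optimal fractional tour has integral degrees, then there is one of cost at most $\LP+w(V)\leq2\,\LP$. The latter holds in particular when \eqref{e:hk} is feasible.
\end{corollary}
\begin{proof}
A fractional tour $x$ costs $\sum_vw(v)d_x(v)\geq w(V)$, with equality for solutions of \eqref{e:hk}. The circuit given by Theorem~\ref{t:round} costs at most $\sum_vw(v)(\lceil d_x(v)\rceil+1)$. Apply this to an optimal $x$.
\end{proof}

Next, consider minimizing the largest number of visits to a vertex. Deciding whether this number can be 1 is the Hamiltonian cycle problem, so the following additive error is the least possible unless P=NP.

\begin{corollary}
For a strongly connected digraph, the least $m$ such that some spanning circuit visits each vertex at most $m$ times can be computed to within an additive error of 1 in polynomial time.
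\end{corollary}
\begin{proof}
By linear programming, compute the minimum $\lambda$ of $\max_vd_x(v)$ over all fractional tours $x$. Then $\lceil\lambda\rceil\leq m\leq\lceil\lambda\rceil+1$ by Theorem~\ref{t:round}.
\end{proof}

The extra visit can be avoided at any one prescribed vertex.

\begin{corollary}\label{c:root}
In Theorem~\ref{t:round}, one can also require that a given vertex $s$ be visited at most $\lceil d_x(s)\rceil$ times.
\end{corollary}
\begin{proof}
Take two copies of the digraph and of $x$, and identify the two copies of $s$. Every nontrivial cut splits at least one copy, so the result is a fractional tour, with degree $2d_x(s)$ at $s$. Theorem~\ref{t:round} gives a circuit with at most $2\lceil d_x(s)\rceil+1$ visits to $s$. Cut it at these visits into closed walks, each of which lies in one copy. One of the copies contains at most $\lceil d_x(s)\rceil$ of these walks, and their concatenation is the desired circuit.
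\end{proof}

This extends Theorem~\ref{t:main} to Hamiltonian paths from $s$ to $t$, where $s\neq t$ and $n\geq3$. Delete from $G_{\leq\tau}$ the arcs entering $s$, the arcs leaving $t$, and the arc $\arc st$. Then identify $s$ and $t$. The least $\tau$ for which \eqref{e:hk} is feasible for the resulting digraph is a lower bound on the optimal bottleneck cost. For this $\tau$, Corollary~\ref{c:root} gives a circuit that visits the identified vertex once and every other vertex once or twice. No shortcut of Lemma~\ref{l:short} can skip the identified vertex, so we obtain a Hamiltonian path from $s$ to $t$ with bottleneck cost at most $3\tau$.

Theorem~\ref{t:main} applies to every $\Delta$-arc-connected digraph in which all indegrees and outdegrees equal $\Delta$, since $x\equiv1/\Delta$ satisfies \eqref{e:hk}. Strongly connected vertex-transitive digraphs are of this kind. They need not be Hamiltonian~\cite{TE}, but we have the following.

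\begin{corollary}
Every strongly connected vertex-transitive digraph has a circuit that visits every vertex once or twice, and its cube is Hamiltonian.
\end{corollary}
\begin{proof}
All indegrees and outdegrees equal some $\Delta$. We recall the standard argument that the digraph is $\Delta$-arc-connected. Among the nonempty proper sets that minimize $|\delta^+(R)|$, let $R$ be a smallest one. Since $|\delta^+(R)|=|\delta^-(R)|$, we have $|R|\leq n/2$. By submodularity, every image of $R$ under an automorphism is equal to $R$ or disjoint from it. Hence all vertices of $R$ have the same number $m\geq1$ of out-neighbors outside $R$. It follows that $|\delta^+(R)|=m|R|\geq m+|R|-1\geq\Delta$.
\end{proof}

Finally, Theorem~\ref{t:ample} gives a criterion that does not refer to a linear program. Let $\omega(G-Z)$ be the largest size of a set of vertices of $G-Z$ none of which can reach another in $G-Z$. If $G$ has a $k$-circuit and $Z\neq\emptyset$, then deleting $Z$ cuts the circuit into at most $k(Z)$ walks, so $\omega(G-Z)\leq k(Z)$. This necessary condition is nearly sufficient.

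\begin{theorem}\label{t:tough}
Let $G$ be strongly connected and let $k:V\to\mathbb Z_{>0}$. If
\[
\omega(G-Z)<k(Z)-|Z|
\]
for every nonempty $Z\subseteq V$, then $G$ has a $k$-circuit. If the reverse of every arc of $G$ is also an arc, then the non-strict inequality suffices.
\end{theorem}
\begin{proof}
We show that $k$ is ample. Suppose that an arborescence $T$ has at least $k(Z)$ exits but no escape path for a nontrivial separation $S$, where $Z:=Z_S$. By Lemma~\ref{l:free}, there are at least $k(Z)-|Z\setminus\{r\}|$ free vertices. A path of $G-Z$ that ends in $W_S$ lies entirely in $W_S$. Hence a path of $G-Z$ from one free vertex to another would be an escape path. This gives $\omega(G-Z)\geq k(Z)-|Z\setminus\{r\}|$, which contradicts the strict inequality.

If $r\in Z$, this also contradicts the non-strict inequality. If $r\notin Z$ and every arc has a reverse, then the component of $G-Z$ containing a free vertex $u$ lies within $D_T(u)$, and so it avoids $r$. The component containing $r$ then gives $\omega(G-Z)\geq k(Z)-|Z|+1$.
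\end{proof}

The second statement of Theorem~\ref{t:tough} is not new: it follows from the theorem of Hasanvand~\cite{Has}, and for constant $k$ it is the conjecture of Jackson and Wormald~\cite{JW}. The first statement is a directed counterpart of it.

\section{Open Problems and Discussion}\label{s:opd}

The main question that we leave open is algorithmic. Each call in the recursion of Lemmas~\ref{l:clear} and \ref{l:relief} makes only polynomially many further calls, but our bound on the depth of the recursion is linear in $n$.

\begin{question}
Given a solution to the Held-Karp relaxation of a digraph, can a circuit that visits every vertex once or twice be found in polynomial time?
\end{question}

An affirmative answer would give a 3-approximation algorithm that outputs a tour. By Theorem~\ref{t:main}, this search problem always has a solution, and solutions are easy to verify. It therefore cannot be NP-hard unless NP=coNP~\cite{MP}.

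Theorem~\ref{t:lower} shows that the symmetric guarantee of 2 cannot be proved against the Held-Karp bound, but it does not rule out the use of a stronger lower bound.

\begin{question}\label{q:two}
Is there a polynomial-time test that accepts every Hamiltonian digraph and rejects every digraph whose square is not Hamiltonian?
\end{question}

Applied to the digraphs $G_{\leq\tau}$, such a test would estimate $\OPT$ within a factor of 2. Conversely, an estimate within any factor below 3, applied to shortest-path metrics, would provide such a test. So, unless P=NP, the best factor within which the optimal value can be estimated in polynomial time is either 2 or 3, according to the answer to Question~\ref{q:two}.

Lastly, the difference between the factors 3 and 2 in Corollary~\ref{c:sum} comes entirely from rounding the degrees up. If the ceiling could be avoided on average, the integrality gap for unit and node-weighted costs would be exactly 2.

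\begin{question}
For every fractional tour $x$, is there a probability distribution on the spanning circuits in its support under which each vertex $v$ is visited at most $d_x(v)+1$ times in expectation?
\end{question}

\end{document}
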